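\documentclass{amsproc}
\usepackage{a4wide,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathrm G}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\w}{\omega}

\begin{document}
\title{An $h$-principle for Half-flat Structures and Exceptional Holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
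Cort\'es, Leistner, Sch\"afer and Schulte-Hengesbach, generalising work of Hitchin, showed that a six-manifold $M$ with a real analytic half-flat $H$-structure extends to a seven-manifold with holonomy contained in $\G_2$ or $\G_2^*$. Here $H$ is any of the real forms $\SU(3)$, $\SU(1,2)$, $\SL(3,\R)$. We show that $M$ has such an extension as soon as it has an $H$-structure at all, and that the holonomy can be made equal to $\G_2$ or $\G_2^*$. More precisely, on any connected six-manifold, compact or not, every $H$-structure is homotopic to an analytic half-flat one which has prescribed cohomology classes and whose evolution has full holonomy. This follows from a parametric $h$-principle for half-flat structures whose extension has no infinitesimal symmetries. We also obtain nearly half-flat structures in every homotopy class on compact six-manifolds, and metrics with holonomy $\G_2$ on all connected noncompact spin seven-manifolds.
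\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
Let $H$ be one of the groups $\SU(3)$, $\SU(1,2)$ and $\SL(3,\R)$. We put $G=\G_2$ in the first case and $G=\G_2^*$ in the other two. An $H$-structure on a six-manifold $M$ is given by a stable two-form $\w$ and a stable three-form $\rho$ of the appropriate type such that
\[ \w\wedge\rho=0,\qquad \hat\rho\wedge\rho=\tfrac23\w^3, \]
where $\hat\rho$ is the dual form of $\rho$. It is \emph{half-flat} if $\rho$ and $\sigma=\frac12\w^2$ are closed. Hitchin \cite{Hi} related half-flat $\SU(3)$-structures on compact manifolds to $\G_2$-metrics by means of the equations
\begin{equation}\label{flow}
\dot\rho=d\w,\qquad \dot\sigma=d\hat\rho .
\end{equation}
The main theorem of Cort\'es, Leistner, Sch\"afer and Schulte-Hengesbach \cite[Theorem 2.3, Corollary 2.6]{CLSS} covers all three groups and all $M$: an analytic half-flat structure evolves to a parallel $G$-structure $\vf=\w\wedge dt+\rho$ on a neighbourhood of $M$ in $M\times\R$. For a fixed initial value neither hypothesis can be dropped. Half-flatness is necessary, and Bryant \cite{Br} found smooth half-flat $\SU(3)$-structures for which \eqref{flow} has no solution.

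We prove that both hypotheses can always be achieved by a homotopy, and that the conclusion can be strengthened at the same time. By Theorem \ref{main}, \emph{every $H$-structure on a connected six-manifold is homotopic to an analytic half-flat structure, with arbitrarily prescribed classes $[\rho]$ and $[\sigma]$, whose evolution has holonomy equal to $G$}. Thus the obvious topological condition for extending $M$ is also sufficient, see Corollary \ref{iff}. For instance, every spin six-manifold has a half-flat $\SU(3)$-structure, and every parallelisable six-manifold has half-flat structures of all three types. This includes the nilmanifolds on which, by Conti \cite{Co}, there is no invariant half-flat $\SU(3)$-structure.

The closest earlier result is due to Crowley and Nordstr\"om \cite[Theorem 1.8, Corollary 1.9]{CN}. They proved the $h$-principle for cocalibrated $\G_2$-structures and deduced that every compact spin seven-manifold is a hypersurface in a manifold with a parallel $\mathrm{Spin}(7)$-structure. The $h$-principle for closed $\SL(3,\C)$-structures is noted in \cite{Do}, and Mayther \cite{Ma1,Ma2} treated further closed stable forms, including split types, by convex integration. All these results concern closed forms subject to an open condition. A half-flat structure is a pair of closed forms subject to seven nonlinear equations, which are analogous to the constraint equations of general relativity.

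In Section \ref{sec2} we study these equations for \emph{regular} structures, that is, those whose extension has no formal infinitesimal automorphisms. This corresponds to the absence of Killing initial data in relativity, cf.\ \cite{BCS}. In Section \ref{sec3} we show that regular half-flat structures are flexible in the sense of Gromov \cite{Gr}. We first construct solutions with folds. The zigzags used here come from holonomic approximation \cite{EM} and its wrinkled versions \cite{PT,FPT}. Then we remove the folds: near each of them we make the solution analytic, evolve it by \eqref{flow}, and push the folded manifold into the seventh dimension. In indefinite signature the resulting hypersurface must stay nondegenerate. This restricts the directions of the folds, and we control them by convex integration in dimension five.

Section \ref{sec4} contains the $h$-principle (Theorem \ref{hprinciple}) and its consequences. We make no claim of completeness for the metrics obtained. The $h$-principle is proved for regular structures; for the space of all half-flat structures it gives surjectivity on homotopy groups, and we leave injectivity open. All manifolds are without boundary.

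\section{Algebraic preliminaries}

\subsection{The constraint map}
We use the conventions of \cite[Section 1]{CLSS}. Let $V=\R^6$. The three groups $H$ are the stabilisers of
\[ \rho_0=e^{135}+\ve(e^{146}+e^{236}+e^{245}),\qquad \w_0=\tau(e^{12}+e^{34})+e^{56} \]
for $(\ve,\tau)=(-1,1),(-1,-1),(1,1)$. The induced metric $g$ is diagonal with entries $(\tau,-\ve\tau,\tau,-\ve\tau,1,-\ve)$. Put
\[ E=\Lambda^3V^*\oplus\Lambda^4V^*,\qquad E'=\Lambda^2V^*\oplus\Lambda^3V^*, \]
and let $\cO\subset E$ be the $\GL(V)$-orbit of $u_0=(\rho_0,\frac12\w_0^2)$. Changing the signs of $e_2,e_4,e_6$ reverses the orientation and fixes $u_0$. Hence $\cO$ is also a $\GL^+(V)$-orbit, and it is connected.

For $(\rho,\sigma)$ near $\cO$ there is a unique $\w$ with $\frac12\w^2=\sigma$ and $\w^3>0$. The volume form $\phi(\rho)=\frac12\hat\rho\wedge\rho$ has derivative $\dot\rho\mapsto\hat\rho\wedge\dot\rho$. We define $C(\rho,\sigma)\in (V\oplus\R)^*\otimes\Lambda^6V^*$ by
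\[ C(\rho,\sigma)(Z)=\iota_X\rho\wedge\sigma+f\left(\tfrac13\w^3-\phi(\rho)\right),\qquad Z=(X,f)\in V\oplus\R . \]
Since $\iota_X\rho\wedge\sigma=-\iota_X\sigma\wedge\rho=-\iota_X\w\wedge\w\wedge\rho$, the equation $C=0$ expresses the two compatibility conditions. So $\cO$ is the zero set of the analytic map $C$ in an invariant open set $\cU\subset E$. Differentiation gives
\begin{equation}\label{dC}
dC(\dot\rho,\dot\sigma)(Z)=b_Z\wedge\dot\sigma-c_Z\wedge\dot\rho,\qquad b_Z=\iota_X\rho+f\w,\quad c_Z=\iota_X\sigma+f\hat\rho .
\end{equation}

\begin{lemma}\label{symbol}
Let $(\rho,\sigma)\in\cO$ and let $\xi\ne0$ be a complex covector. Then $Z\mapsto(\xi\wedge b_Z,\xi\wedge c_Z)$ is injective on $V_\C\oplus\C$. In particular, for real $\xi\neq0$ the map $E'\ni v\mapsto dC(\xi\wedge v)$ is surjective.
\end{lemma}
\begin{proof}
Let $V_\C=V'\oplus V''$ be the eigenspace decomposition of the (para-)complex structure of $\rho$. Then $\rho=\Omega'+\Omega''$ with volume forms of $V'$ and $V''$, and $\w$ is a nondegenerate pairing of $V'$ with $V''$. By symmetry we may assume $\xi'\ne0$. Let $Z$ be in the kernel. The $(2,1)$-part of $\xi\wedge b_Z$ is
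\[ \xi''\wedge\iota_{X'}\Omega'+f\,\xi'\wedge\w\in\Lambda^2V'^*\otimes V''^* . \]
The first summand has rank at most one and $\xi'\wedge\w$ has rank two, so $f=0$. The $(1,2)$-part now gives $X''=0$. Multiplication by $\w$ is injective on two-forms, so $\xi\wedge c_Z=0$ implies $\xi\wedge\iota_{X'}\w=0$. The $(1,1)$-part of this equation gives $X'=0$. The last assertion is dual to the first by \eqref{dC}.
\end{proof}

\subsection{Restriction to a hyperplane}
We call a covector $\xi$ \emph{admissible} for $u\in\cO$ if $-\ve g_u(\xi,\xi)>0$. Write $(x,z)\in\R^5\times\R$ for the coordinates of $V$, and let $\cO_z\subset\cO$ be the open set on which $dz$ is admissible.

\begin{lemma}\label{ample}
Restriction to $\R^5$ is a fibre bundle projection of $\cO_z$ onto an open set $\cS\subset(\Lambda^3\oplus\Lambda^4)\R^{5*}$. For $0\neq\xi\in\R^{5*}$, the intersection of $\cS$ with any translate of $\xi\wedge(\Lambda^2\oplus\Lambda^3)\R^{5*}$ is either empty, or connected with the whole translate as its convex hull.
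\end{lemma}
\begin{proof}
The group $H$ is transitive on covectors of square $-\ve$. Hence the stabiliser of $\R^5$ in $\GL(V)$ is transitive on $\cO_z$. By equivariance, restriction is a fibre bundle over the $\GL(5,\R)$-orbit $\cS$ of $(e^{135}+\ve e^{245},e^{1234})$.

Using $e^{12345}$, identify a three-form and a four-form with a bivector $\pi$ and a vector $v$, and consider the number $\Delta=\pi^2\wedge v$. Under $\GL(5,\R)$ it is multiplied by the square of the determinant. If $\Delta\ne0$, then $\pi=e_{12}+e_{34}$ and $v=e_5$ in some basis, and after rescaling this basis the pair of forms is $(e^{125}+e^{345},\pm e^{1234})$. Thus $\{\Delta>0\}$ and $\{\Delta<0\}$ are orbits, and $\cS$ is one of them.

We may take $\xi=e^5$. The translate then consists of the pairs $\pi=e_5\wedge a+\pi'$, $v=be_5+v'$, where $(a,b)\in\R^4\oplus\R$ is fixed and $(\pi',v')\in\Lambda^2\R^4\oplus\R^4$ is arbitrary. On it, $\Delta$ is the quadratic form $b\,\pi'^2+2a\wedge\pi'\wedge v'$. This form is zero if $(a,b)=0$. Otherwise it has signature $(3,3)$ on some six-dimensional subspace, so the sets where it is positive or negative are connected. They are open cones invariant under $-1$, so their convex hull is everything.
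\end{proof}

\section{The half-flat equations}\label{sec2}

\subsection{Regular solutions}
Let $M$ be an oriented six-manifold with an auxiliary Riemannian metric. An $H$-structure with $\w^3>0$ is a pair of forms $u=(\rho,\sigma)$ with values in $\cO$, and it is half-flat if $du=0$. Fix a closed pair $\bar u\in\Omega^3M\oplus\Omega^4M$. We call $y\in\Omega^2M\oplus\Omega^3M$ a \emph{potential}. If $\bar u+dy$ has values in $\cU$, we put
\[ \cD(y)=C(\bar u+dy), \]
and we call $y$ a \emph{solution} if $\cD(y)=0$. Solutions describe the half-flat structures in the class $[\bar u]$. In local arguments we absorb a primitive of $\bar u$ into $y$ and assume $\bar u=0$.

By \eqref{dC}, the formal adjoint of the linearisation $L_y$ of $\cD$ is, up to a bundle isomorphism,
\[ L_y^*Z=(db_Z,dc_Z),\qquad Z\in\Gamma(TM\oplus\R). \]
Let $T_k(y)$ be the bundle map $j^{k+1}Z\mapsto j^k(L_y^*Z)$. It depends analytically on $j^{k+2}y$.

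\begin{definition}
The potential $y$, or the pair $\bar u+dy$, is \emph{$k$-regular} at $p$ if $T_k(y)$ is injective at $p$. It is \emph{regular} at $p$ if it is $k$-regular at $p$ for some $k$.
\end{definition}

The condition of $k$-regularity is open. Where it holds, we have
\begin{equation}\label{left}
j^{k+1}Z=(T_k^tT_k)^{-1}T_k^t\,j^k(L_y^*Z).
\end{equation}
Differentiating this identity shows that $k$-regularity implies $(k+1)$-regularity, so one value of $k$ suffices on any compact set. Regular half-flat structures are preserved by all local diffeomorphisms, since a change of orientation only changes the signs of $\w$ and $\hat\rho$. In coordinates we put $F_k(y)=\det(T_k^tT_k)$. We say that a tensor is \emph{flat at $p$} if its Taylor series at $p$ vanishes.

\begin{lemma}\label{formal}
Suppose that $dy(p)\in\cO$. Then $y$ is regular at $p$ if and only if $L_y^*Z=0$ has no nonzero formal power series solution at $p$. This is the case if some $F_k(y)$ is not flat at $p$.
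\end{lemma}
\begin{proof}
By Lemma \ref{symbol} and the Nullstellensatz, the maximal minors of the symbol of $L_y^*$ at $p$ generate an ideal containing all monomials of some degree $k_0$. By Cramer's rule, every solution of the principal part, with coefficients frozen at $p$, is a polynomial of degree less than $k_0$. Hence the projections $\ker T_{k}\to\ker T_{k-1}$ at $p$ are injective for $k\ge k_0$, and therefore bijective for large $k$. If no kernel is zero, there is thus a nonzero formal solution. The converse follows from \eqref{left}.

If $Z\ne0$ is a formal solution, then $j^{k+1}Z$ is a nonzero vector in the kernel of $T_k^tT_k$ over the ring of formal power series. This ring is an integral domain, so the Taylor series of $F_k(y)$ vanishes.
\end{proof}

Let $\vf$ be a parallel $G$-structure on a seven-manifold and put $\psi=-\ve*\vf$. On an oriented hypersurface $M$ whose unit normal has square $-\ve$, the pair $(\vf,\psi)$ restricts to a half-flat $H$-structure. Choose the sign of the normal $n$ so that $\w=\iota_n\vf$ has $\w^3>0$. The normal exponential map then gives
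\begin{equation}\label{normal}
\vf=\w_t\wedge dt+\rho_t,\qquad \psi=dt\wedge\hat\rho_t+\sigma_t,\qquad g_\vf=g_t-\ve\,dt^2,
\end{equation}
where $(\rho_t,\sigma_t)$ solves \eqref{flow}, see \cite[Section 1.3, Proposition 2.2]{CLSS}.

\begin{lemma}\label{ambient}
The structure induced on $M$ is regular at $p$ if and only if there is no nonzero formal vector field $W$ at $p$ with $\mathcal L_W\vf=0$. In particular, regularity at $p$ does not depend on the choice of such a hypersurface through $p$.
\end{lemma}
\begin{proof}
Identify $Z=(X,f)$ with $X+fn$. By \eqref{normal}, $L_y^*Z$ is the restriction of $\mathcal L_W(\vf,\psi)$ to $M$, for any extension $W$ of $Z$. So a formal infinitesimal automorphism $W$ restricts to a formal solution $Z$. If $Z=0$, then $W(p)=0$ and the skew-symmetric map $\nabla W(p)$ vanishes on a hyperplane. Hence $\nabla W(p)=0$, and the formal Killing field $W$ is zero.

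Conversely, let $Z$ be smooth with $L_y^*Z$ flat at $p$. Choose local embeddings $i_s$ of $M$ which start at the inclusion with velocity $Z$, and let $I_s$ be their normal exponential maps. Then $\partial_s|_{s=0}\,i_s^*(\vf,\psi)$ is flat at $p$. By \eqref{flow}, all $t$-derivatives of $I_s^*\vf$ at $t=0$ are universal differential expressions in $i_s^*(\vf,\psi)$. Therefore $\partial_s|_{s=0}\,I_s^*\vf$ is flat at $(p,0)$, and $\partial_s|_{s=0}I_s$ is a formal infinitesimal automorphism extending $Z$. Now apply Lemma \ref{formal}.
\end{proof}

\subsection{Local corrections}
From now on $Q$ denotes a compact cube of parameters. A \emph{family} on an open subset of $Q\times M$ is smooth along $M$, with all derivatives along $M$ jointly continuous. Convergence means locally uniform convergence of these derivatives.

By \eqref{left}, $L_y^*$ has a left inverse on the set of $k$-regular potentials. It is a differential operator of order $k$ whose coefficients are smooth functions of a finite jet of $y$. Its adjoint is a right inverse of $L_y$ of the same kind, cf.\ \cite[2.3.8]{Gr}. This is the hypothesis of Gromov's version of the Nash implicit function theorem \cite[2.3.2, Main Theorem]{Gr}, which gives the following.

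\begin{theorem}[Nash, Gromov]\label{NG}
Let $\mathcal A$ be the space of $k$-regular potentials on an open set $U$, let $K\subset U$ be compact and let $\delta>0$. There is a continuous map $S$ into $\mathcal A$, defined near $\mathcal A\times\{0\}$ in $\mathcal A\times\{e\mid\operatorname{supp}e\subset K\}$, such that
\[ \cD(S(y,e))=\cD(y)+e,\qquad S(y,0)=y, \]
and $S(y,e)(p)$ depends only on the restriction of $(y,e)$ to the $\delta$-ball about $p$.
\end{theorem}

\begin{Cor}\label{correct}
Let $y$ be a regular family on an open set $W\subset Q\times M$ and let $K\subset W$ be compact. Let $y_n\to y$ and $e_n\to0$ with $\operatorname{supp}e_n\subset K$. For large $n$ there are families $y_n'\to y$ with $\cD(y_n')=\cD(y_n)+e_n$ which agree with $y_n$ outside a prescribed neighbourhood of $K$.
\end{Cor}
\begin{proof}
Cover $K$ by finitely many products of cubes and balls which are relatively compact in $W$. Split $e_n$ by a subordinate partition of unity, and apply Theorem \ref{NG} with small $\delta$ to one summand after the other.
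\end{proof}

In particular, suppose that $y$ is a solution and that the $y_n$ are regular solutions outside $K$. Taking $e_n=-\cD(y_n)$ turns them into regular solutions on $W$. We refer to this as \emph{gluing} when $y_n$ is obtained by interpolating between two solutions with a fixed cut-off function.

\subsection{Solutions near a hyperplane}
Consider the vector bundle over $\cO$ whose fibre at $u$ is the orthogonal complement in $E'$ of the kernel of $v\mapsto dC_u(dz\wedge v)$. By Lemma \ref{symbol}, the map $(u,v)\mapsto u-dz\wedge v$ defines a tubular neighbourhood $\cU'$ of $\cO$. Thus $\cU'$ is connected and there is an analytic map $v:\cU'\to E'$ with $u+dz\wedge v(u)\in\cO$ and $v|_\cO=0$.

Let $y$ be a potential with $dy\in\cU'$ along $z=0$. We define a formal series
\[ \cR y=y+\sum_{j\ge1}z^jv_j(x)\qquad\text{with}\qquad\cD(\cR y)=0 \]
as follows. Put $v_1=v(dy|_{z=0})$. For $j\ge2$, the coefficient of $z^{j-1}$ in $\cD(\cR y)$ is $j\,dC(dz\wedge v_j)$ plus terms which are already known. Let $v_j$ be the element of least norm which makes it vanish. Every jet of $\cR y$ at $(x,0)$ is an analytic function of a finite jet of $y$ at that point. If $\cD(y)$ is flat at $(x,0)$, then $\cR y$ and $y$ have the same Taylor series there.

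A formal solution at the origin determines a formal metric $g_\vf$ by \eqref{flow} and \eqref{normal}. We say that it has \emph{full holonomy} if the values at the origin of the curvature $R$ and its covariant derivatives span a space of endomorphisms of dimension $14$. Among formal solutions this property, like regularity, is guaranteed by the nonvanishing of a minor depending on a finite jet.

\begin{lemma}\label{germ}
For each $H$ there is a germ of a regular solution with full holonomy.
\end{lemma}
\begin{proof}
Take a compact simply connected manifold with holonomy $\G_2$ \cite{Jo}. It is Ricci-flat, hence analytic, and it has no nonzero Killing fields by Bochner's theorem. By Nomizu \cite{No}, every formal Killing field on a simply connected analytic Riemannian manifold comes from a global one. So any hypersurface germ is regular by Lemma \ref{ambient}. It has full holonomy because the metric is analytic. This settles the case $H=\SU(3)$.

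Over $\C$, every compatible pair can be brought to the form $\w=e^{14}+e^{25}+e^{36}$, $\rho=\mathrm{const}\cdot(e^{123}+e^{456})$. Hence the normal forms for the three groups are related by a complex linear change of coordinates and a substitution $\rho\mapsto c\rho$, $c\in\C^*$. This also identifies the holomorphic extensions of $\phi(\rho)$ near the normal forms. Indeed, their squares are constant multiples of the same quartic invariant, and both equal $\frac13\w^3$ at the normal form. So the complex formal solutions for the three groups correspond to each other. The correspondence preserves the rank of $T_k$. After the substitution $t\mapsto ct$ it multiplies $\vf$ by $c$, so it also preserves the Levi-Civita connection. Consequently, for each $H$ there is a complex formal solution with $dy(0)=u_0$ which is regular and has full holonomy.

On the affine space of power series with $dy(0)=u_0$, the values at $0$ of $T_k$ and $\nabla^jR$ for $\cR y$ are real polynomials in the Taylor coefficients of $y$. Since $\cR$ fixes complex formal solutions, a product of two suitable minors is nonzero at a complex point. It is therefore nonzero at a real point. By Borel's lemma we obtain a smooth $y$ whose Taylor series is a regular formal solution with full holonomy. Finally, apply Corollary \ref{correct} to $e_n=-\chi(n\,\cdot)\cD(y)$, where $\chi$ is a cut-off function equal to $1$ near $0$. This sequence tends to zero because $\cD(y)$ is flat at $0$.
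\end{proof}

\begin{Prop}\label{slice}
Let $A\subset B\subset Q\times\R^5\subset Q\times\R^6$ with $A$ and $B$ compact. Let $y$ be a family of potentials near $B$ which satisfies $dy\in\cO$ on $B$ and is a regular solution near $A$. Then there is a family $y'$ of regular solutions near $B$ such that $y'=y$ near $A$ and $dy'$ is as close to $dy$ on $B$ as we wish.
\end{Prop}
\begin{proof}
Choose $k$ such that the germ of Lemma \ref{germ} is $k$-regular. Along $z=0$ we have $F_k(\cR y)=\Gamma(j^ry)$ for some $r$. Here $\Gamma$ is an analytic function on the connected set of $r$-jets with $dy\in\cU'$, and it is not identically zero.

Choose a compact set $B'\subset B\setminus A$ such that $y$ is a regular solution near $\overline{B\setminus B'}$. Let $\chi(q,x)$ be a cut-off function equal to $0$ near $A$ and to $1$ near $B'$. Put
\[ y^1=y+\chi\,(a+w-y), \]
where $a$ is a polynomial in $(q,x,z)$ approximating $y$, together with sufficiently many derivatives in $(x,z)$, and $w$ is a small polynomial in $(x,z)$. Then $\cR y^1$ is defined near $B$, its differential is close to $dy$ on $B$, and it is regular on $\overline{B\setminus B'}$.

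Cover $B'$ by finitely many products $Q_i\times B_i$ of cubes and open balls in $\R^5$ on which $\chi=1$ and $\cR y^1$ is defined. Choose $m>\dim Q$ points in each $B_i$. Let $w$ range over a small ball in the space of polynomials of a fixed degree, so large that the $r$-jets at these points can be prescribed freely. For fixed $i$, consider the pairs $(q,w)$ for which $\Gamma(j^r(a_q+w))$ vanishes at all $m$ points. They form the preimage, under a submersion, of a product of $m$ proper analytic subsets. This is a countable union of submanifolds of codimension at least $m$, so its projection to the $w$-space has measure zero. Hence, for almost all $w$ and all $q\in Q_i$, the analytic function $F_k(\cR y^1_q)|_{B_i}$ is not identically zero. It is then nowhere flat, and $\cR y^1$ is regular on $B'$ by Lemma \ref{formal}.

Borel summation gives a family $y^2$ with Taylor series $\cR y^1$ along $z=0$. It equals $y$ near $A$, where all $v_j$ vanish, and it is regular near $B$. Since $\cD(y^2)$ is flat along $z=0$, the sequence $e_n=-\chi'(q,x)\chi''(nz)\cD(y^2)$ tends to zero. Here $\chi'$ and $\chi''$ are cut-off functions equal to $1$ near $B$ and near $0$. The supports of the $e_n$ lie in a compact set disjoint from $A$, and Corollary \ref{correct} gives $y'$.
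\end{proof}

\subsection{Analytic approximation}
We give $M$ a real analytic structure and embed it properly and analytically in some $\R^N$. We may take the auxiliary metric to be analytic, and every cohomology class has an analytic representative $\bar u$, see \cite{Ca,Gra}.

\begin{Prop}\label{analytic}
\begin{enumerate}[(i)]
\item Let $y$ be a family of regular solutions on $Q\times U$, where $U\subset\R^6$ is open, and let $K\subset U$ be compact. Near $Q\times K$, it is a limit of families of solutions each of which extends holomorphically, and continuously in $q$, to a complex neighbourhood of $K$.
\item Every regular solution on $M$ can be approximated by analytic solutions, simultaneously in the fine $C^2$-topology and in the $C^\infty$-topology on a given compact set.
\end{enumerate}
\end{Prop}
\begin{proof}
Let $y$ be a regular solution on $M$, and regard $L_y^*$ as the metric adjoint. Its symbol is injective. For small balls $B\Subset B'$, the interior elliptic estimate and \eqref{left} give
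\[ \|Z\|_{H^1(B)}\le c\left(\|L_y^*Z\|_{L^2(B')}+\|Z\|_{H^{-k}(B')}\right)\le c'\|L_y^*Z\|_{L^2(B')}. \]
Summing with small weights, we find a continuous function $\kappa>0$ with $\|\kappa\, j^1Z\|_{L^2}\le\|L_y^*Z\|_{L^2}$ for all compactly supported $Z$. Choose a first order operator $P$ with analytic coefficients and a fine $C^2$-neighbourhood $\mathcal N$ of $y$ such that, pointwise and for all $y'\in\mathcal N$,
\[ |(P-L_y^*)Z|\le\tfrac14\kappa|j^1Z|,\qquad |(L_{y'}^*-L_y^*)Z|\le\tfrac14\kappa|j^1Z|. \]
Then
\begin{equation}\label{coercive}
\langle L_{y'}PZ,Z\rangle_{L^2}=\langle PZ,L_{y'}^*Z\rangle_{L^2}\ge\tfrac7{16}\|\kappa\,j^1Z\|_{L^2}^2 .
\end{equation}
So $L_{y'}P$ is strongly elliptic, and its Dirichlet problem is uniquely solvable on every compact domain $D$ with smooth, possibly empty, boundary. The implicit function theorem in H\"older spaces and elliptic regularity yield:
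\begin{itemize}
\item[($*$)] If $y'\in\mathcal N$ is a solution and $a_l\to y'$ in $C^\infty(D)$, then for large $l$ there are $Z_l\to0$ in $C^\infty(D)$ with $\cD(a_l+PZ_l)=0$.
\end{itemize}
If $a_l$ is analytic, then $Z_l$ solves an analytic elliptic system. It is therefore analytic in the interior of $D$ by Morrey's theorem \cite{Mo}. Taking $D=M$ proves (ii) for compact $M$.

For (i), take $K\Subset D\subset U$, and let $P$ and $a_l$ have coefficients which are polynomials in $(q,x,z)$. All the estimates above are uniform on $Q$, and $Z_l$ is continuous in $q$. The radius and the bounds of the holomorphic extension in Morrey's theorem depend only on the ellipticity constants, on analytic bounds for the system and on a H\"older norm of the solution. For fixed $l$ they are thus uniform in $q$, and the extension is continuous in $q$ by Vitali's theorem.

For noncompact $M$ we combine ($*$) with Whitney's approximation scheme. Exhaust $M$ by compact domains $\emptyset=D_0\Subset D_1\Subset\cdots$ with $D_n\supset M\cap\{|x|\le3n+1\}$ for $n\geq1$. We construct regular solutions $y_n\in\mathcal N$ with
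\[ y_n=a_n+PZ_n\quad\text{on }D_n, \]
where $Z_n$ is smooth on $M$ and $a_n$ is the pullback of a pair of forms on $\R^N$ with entire coefficients. Start with $y_0=y$, $a_0=0$ and $Z_0=0$.

On $D_{n+2}$, the remainder $y_n-a_n-PZ_n$ is the pullback of a compactly supported pair of forms on $\R^N$ which vanishes for $|x|<3n$. Let $r_l$ be its convolutions with Gaussians of variance tending to zero. They are entire and converge to it in $C^\infty(\R^N)$. For $n\geq1$ they tend to zero uniformly on the complex ball $|\zeta|\le n$, since there $\operatorname{Re}\sum(\zeta_i-x_i)^2\ge3n^2$ whenever $|x|\ge3n$. By ($*$) there are $Z'_l\to0$ such that $a_n+r_l+P(Z_n+Z_l')$ is a solution on $D_{n+2}$. For large $l$, glue it to $y_n$ in $D_{n+2}\setminus D_{n+1}$ to obtain $y_{n+1}$. Put $a_{n+1}=a_n+r_l$ and $Z_{n+1}=Z_n+\chi Z'_l$, where $\chi$ is a cut-off function equal to $1$ near $D_{n+1}$.

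The changes at each step are arbitrarily small. We can therefore arrange that $a_n$ converges to an entire $a$, that $Z_n$ converges to a smooth $Z$, and that $y_n$ converges to a solution $a+PZ\in\mathcal N$ as close to $y$ as required. By Morrey's theorem $Z$ is analytic.
\end{proof}

\section{Flexibility of half-flat structures}\label{sec3}

\subsection{Folding and unfolding}
The next proposition is the central step.

\begin{Prop}\label{key}
Let $U\subset\R^6$ be an open box, let $K\subset Q\times U$ be compact and let $W$ be a neighbourhood of $K$. Let $y$ be a family of potentials on $Q\times U$ which is a regular solution outside $K$. Suppose that there is a continuous map $u:Q\times U\to\cO_z$ with $u=dy$ outside $K$. Then there is a family of regular solutions on $Q\times U$ which equals $y$ outside a compact subset of $W$.
\end{Prop}
\begin{proof}
Choose compact sets $K\Subset K_1\Subset\dots\Subset K_5\subset W$, each contained in the interior of the next.

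\emph{Step 1: solutions near the slices $z=c$.}
By Lemma \ref{ample}, the condition $dw\in\cS$ on a pair $w$ of forms of degrees two and three in dimension five is an open ample differential relation. Such relations satisfy the relative parametric $h$-principle, by Gromov's convex integration theorem \cite[2.4]{Gr}, \cite[Chapter 18]{EM}. We apply this on the slices, with parameters $(q,c)$. The restriction of $u$ to the slices defines a formal solution, which outside $K$ is given by the pullbacks $y_q|_c$ of $y_q$. We obtain a family $w_{q,c}$ with $dw_{q,c}\in\cS$, equal to $y_q|_c$ outside a compact subset of the interior of $K_1$. Moreover, $dw$ is homotopic in $\cS$ to the restriction of $u$ by a homotopy supported in that subset.

Lift this homotopy to the bundle $\cO_z\to\cS$ and smooth its endpoint within the fibres. This gives a lift $u'$ of $dw$ which is smooth in $x$ and equals $dy$ outside $K_1$. There is a unique pair of forms $v_{q,c}$ in the variables $x$ such that
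\[ y_q+(w_{q,c}-y_q|_c)+(z-c)\,v_{q,c} \]
has differential $u'$ along $z=c$. This potential equals $y_q$ at $(x,z)$ whenever $(q,x,c)\notin K_1$.

Apply Proposition \ref{slice} to it, with parameters $(q,c)$ and with $z-c$ in place of $z$, taking $B=K_5$ and $A=K_5\setminus\operatorname{int}K_2$. Extend the result by $y_q$. We obtain $\delta>0$ and a family of regular solutions $y_{q,c}$ on the slabs $U\cap\{|z-c|<\delta\}$, for which $dz$ is admissible, such that
\[ y_{q,c}(x,z)=y_q(x,z)\qquad\text{if }(q,x,c)\notin K_2 . \]

\emph{Step 2: a folded solution.}
Let $\theta:Q\times U\to[0,1]$ be smooth, equal to $1$ on $K_4$ and supported in the interior of $K_5$. Fix $0<\alpha<\delta/4$ so small that $\alpha|\partial_z\theta|<1$ and
\begin{equation}\label{cone}
dz+\xi\ \text{ is admissible for }dy_{q,c}(x,z)
\end{equation}
whenever $|\xi|\le\alpha\max|d_x\theta|$, $(q,x,c)\in K_5$ and $|z-c|\le\delta/2$.

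As $n\to\infty$, the family $y_{q,c-2\pi/n}$ converges to $y_{q,c}$ on $|z-c|<\delta/2$. For large $n$, gluing with parameters $(q,c)$ therefore gives regular solutions $\bar y_{q,c}$ on these slabs such that
\[ \bar y_{q,c}=\begin{cases} y_{q,c-2\pi/n}&\text{if }z-c\le-\alpha/2,\\ y_{q,c}&\text{if }z-c\ge\alpha/2,\\ y_q&\text{if }(q,x,c)\notin K_3.\end{cases} \]
Fix such an $n$, with $2\pi/n$ smaller than $\delta/4$, than the distance from each $K_i$ to the complement of $K_{i+1}$, and than the distance from $\operatorname{supp}\theta$ to the complement of $K_5$. Put $c_j=2\pi j/n$ and
\[ \Psi_q(x,z)=(x,h),\qquad h=z+\alpha\,\theta(q,x,z)\sin nz . \]
Define
\[ \hat y_q=\begin{cases}\Psi_q^*\,\bar y_{q,c_j}&\text{if }|n(z-c_j)|<\pi/3,\\ \Psi_q^*\,y_{q,c_j}&\text{if }\pi/4<n(z-c_j)<7\pi/4.\end{cases} \]
The definitions overlap where $\pi/4<|n(z-c_j)|<\pi/3$. If $(q,x,c_j)\in K_3$, then $\theta=1$ there, so $h-c_j$ has the sign of $z-c_j$ and modulus greater than $\alpha/2$. Otherwise both expressions equal $\Psi_q^*y_q$. In either case they agree. Thus $\hat y$ is a family of potentials on $Q\times U$, equal to $y$ outside $K_5$.

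It is a regular solution outside the compact set $\Sigma=\{\partial_zh=0\}$, because $\Psi_q$ is a local diffeomorphism there. Since
\[ \partial_zh=1+\alpha\,\partial_z\theta\,\sin nz+\alpha n\,\theta\cos nz, \]
the set $\Sigma$ is contained in the union of the finitely many nonempty disjoint open sets
\[ W_j=\{\theta>0,\ \pi/2<n(z-c_j)<3\pi/2\}. \]
In particular, each $\Sigma_j=\Sigma\cap W_j$ is compact.

\emph{Step 3: removal of the folds.}
Fix $j$. On $W_j$ we have $\hat y_q=\Psi_q^*y_{q,c_j}$, and $\Psi$ maps $W_j$ into a compact subset of the slab. Near this subset, choose analytic families of solutions $y^l_q\to y_{q,c_j}$ by Proposition \ref{analytic}(i). By the Cauchy--Kovalevskaya theorem, \eqref{flow} has a solution with initial value $dy^l_q$ for $|t|<t_l$. Here $t_l>0$ is independent of $q$, and the solution is continuous in $q$. By \cite[Theorem 2.3]{CLSS}, it defines a parallel $G$-structure \eqref{normal}. Equations \eqref{flow} show that
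\[ Y^l_q=y^l_q+\int_0^t(\w_s,\hat\rho_s)\,ds \]
satisfies $dY^l_q=(\vf,\psi)$ in dimension seven.

For $\eta>0$ the map
\[ \Psi_{q,\eta}(x,z)=(x,h,\eta z) \]
is an embedding. Its image has conormal $\zeta-\eta^{-1}(\partial_zh)\,dt$, where $\zeta=dz-\alpha\sin(nz)\,d_x\theta$. The square of this conormal, multiplied by $-\ve$, is
\[ -\ve g_t(\zeta,\zeta)+\eta^{-2}(\partial_zh)^2 . \]
By \eqref{cone} this is positive if $l$ is large and $\eta$ is small, depending on $l$. Hence $\Psi_{q,\eta}^*Y_q^l$ is a solution on $W_j$. For large $l$, the hypersurfaces $t=\mathrm{const}$ are regular for small $|t|$, by openness. So this solution is regular by Lemma \ref{ambient}.

For fixed $l$ it converges to $\Psi_q^*y^l_q$ as $\eta\to0$. We can therefore choose $\eta_l$ such that $\Psi_{q,\eta_l}^*Y_q^l$ is a sequence of families of regular solutions on $W_j$ which converges to $\hat y$. Interpolate between it and $\hat y$ with a cut-off function which equals $1$ near $\Sigma_j$ and has compact support in $W_j$. The interpolation takes place in a compact subset of $W_j\setminus\Sigma_j$, where $\hat y$ is a regular solution. So gluing is possible for large $l$. Doing this for every $j$ completes the proof.
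\end{proof}

\subsection{Extension of deformations}
In indefinite signature, one coordinate function need not have admissible differential throughout a given deformation. We therefore cut the deformation into small pieces and carry them out in disjoint layers.

\begin{lemma}\label{layers}
Let $U\subset M$ be open, let $A\subset U$ be compact, and let $y_{q,s}$, $(q,s)\in Q\times[0,1]$, be a family of regular solutions on $U$. Suppose that it is independent of $s$ for $q$ near a closed set $Q_0\subset Q$. Then there is a family $\tilde y_q$ of regular solutions on $U$ which equals $y_{q,1}$ near $A$, and equals $y_{q,0}$ outside a compact subset of $U$ and for $q\in Q_0$.
\end{lemma}
\begin{proof}
Shrinking $U$, we may assume that $\overline U$ is compact and that the family is defined and $k$-regular near $\overline U$. Let $\nu:U\to[0,1]$ be smooth and equal to $1$ near $A$, with compact support $D$. Choose an open set $U'$ with $D\subset U'\Subset U$. By compactness there are $\delta,\delta'>0$ with the following property. For each $(q_0,s,p)\in Q\times[0,1]\times D$, there is a coordinate box in $U'$ containing the $3\delta$-ball about $p$, on which $dz$ is admissible for every $H$-structure that is $\delta'$-close to some $\bar u+dy_{q,s}$ with $|q-q_0|_\infty\le3\delta$.

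Let $\chi$ be a cut-off function on $U$ equal to $1$ on $U'$. Put $\Pi(y)=S(y,-\chi\cD(y))$, where $S$ is given by Theorem \ref{NG} for this $\delta$. The map $\Pi$ is defined near the compact set of all $y_{q,s}$. It fixes solutions, and its values are regular solutions on $U'$.

Take a partition of unity $\chi_1,\dots,\chi_l$ on $Q\times\overline U$ with supports of diameter less than $\delta$. Join $y_{q,0}$ to $y_{q,1}$ by the polygon with successive vertices
\[ y_{q,i/n}+(\chi_1+\dots+\chi_r)(y_{q,(i+1)/n}-y_{q,i/n}),\qquad 0\le i<n,\quad 0\le r\le l . \]
It has $m=nl$ edges. For large $n$ we can apply $\Pi$ to it. We obtain a path $w_{q,s}$, $s\in[0,m]$, of regular solutions on $U'$ from $y_{q,0}$ to $y_{q,1}$. On each interval $[j-1,j]$ its structures are $\delta'$-close to that of some $y_{q,i/n}$. By the locality of $S$, the path is constant on this interval outside a closed set $C_j\subset Q\times U'$ of diameter less than $3\delta$, which is disjoint from $Q_0\times U'$.

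Let $\lambda_j$ be a smooth function of $\nu$ with values in $[0,1]$, equal to $0$ for $m\nu\le j-\frac23$ and to $1$ for $m\nu\ge j-\frac13$. Consider the family of potentials and the continuous family of $H$-structures
\[ (1-\lambda_j)w_{q,j-1}+\lambda_jw_{q,j},\qquad u_q(p)=(\bar u+dw_{q,s})(p)\big|_{s=j-1+\lambda_j(p)} . \]
Outside the compact set $K_j=C_j\cap\{j-\frac23\le m\nu\le j-\frac13\}$, the potential is a regular solution with structure $u$. If $K_j$ is nonempty, it lies in the interior of a product of a subcube of $Q$ and a coordinate box on which $dz$ is admissible for $u$. Apply Proposition \ref{key} with a small neighbourhood of $K_j$. This gives a family of regular solutions on $U'$ which equals $w_{q,j-1}$ near $\{m\nu\le j-1\}$, equals $w_{q,j}$ near $\{m\nu\ge j\}$, and equals $y_{q,0}$ for $q\in Q_0$. We let $\tilde y$ be this family on $\{j-1\le m\nu\le j\}$, for $j=1,\dots,m$, and $y_{q,0}$ outside $D$.
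\end{proof}

\begin{Prop}\label{flexible}
Let $A$ and $U$ be as above and let $y_{q,s}$ be any family of regular solutions on $U$. There is a family $\tilde y_{q,s}$ of regular solutions on $U$ which equals $y_{q,s}$ near $A$, and equals $y_{q,0}$ for $s=0$ and outside a compact subset of $U$.
\end{Prop}
\begin{proof}
Shrink $U$ as before, let $\chi$ be a cut-off function equal to $1$ near $A$, and put $y'=y_{q,0}+\chi(y_{q,s}-y_{q,0})$. For $s$ in some interval $[0,s_0]$, $s_0>0$, the family $\bar y_{q,s}=S(y',-\cD(y'))$ has the required properties, provided that $\delta$ in Theorem \ref{NG} is small. Let $U_1$ be a neighbourhood of $A$ on which $\bar y=y$, and put $s'=\min(s,s_0)$. Apply Lemma \ref{layers} on $U_1$, with parameters $(q,s)$, to the paths $r\mapsto y_{q,s'+r(s-s')}$. These are constant for $s$ near $0$. Extend the result to $U$ by $\bar y_{q,s'}$.
\end{proof}

\section{Existence of half-flat structures and of metrics with exceptional holonomy}\label{sec4}

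\subsection{Half-flat structures and parallel $G$-structures}

\begin{theorem}\label{hprinciple}
Let $M$ be an oriented six-manifold, let $H$ be a real form of $\SL(3,\C)$, and let $a\in H^3(M,\R)$ and $b\in H^4(M,\R)$. The inclusion of the space of regular half-flat $H$-structures with $[\rho]=a$ and $[\sigma]=b$ into the space of all $H$-structures is a weak homotopy equivalence.
\end{theorem}
\begin{proof}
Let $\bar u$ represent $(a,b)$ and let $\Phi$ be the sheaf of regular solutions. A sheaf is \emph{flexible} if restriction from germs near $B$ to germs near $A$ is a Serre fibration for all compact sets $A\subset B$. By Proposition \ref{flexible}, $\Phi$ is flexible. So is the sheaf of all $H$-structures, since it consists of the sections of a fibre bundle. Gromov's homomorphism theorem \cite[2.2.1, p.~77]{Gr} states that a morphism of flexible sheaves which is a weak equivalence on every stalk is a weak equivalence on the sections over every open set. We apply it to $y\mapsto\bar u+dy$.

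We have to check that $y\mapsto dy(0)$ is a weak equivalence from the stalk of $\Phi$ at $0\in\R^6$ to $\cO$. Let $u:Q\to\cO$ be given together with a lift over $\partial Q$. After a homotopy relative to $\partial Q$, we may assume that the lift is given on a collar. Using potentials with linear coefficients and a partition of unity on $Q$, extend it from a smaller collar to a family of potentials with $dy_q(0)=u_q$. Proposition \ref{slice}, with $A=\partial Q\times\{0\}$ and $B=Q\times\{0\}$, now gives a lift of a map homotopic to $u$ relative to $\partial Q$.

Thus $\Phi(M)$ is weakly equivalent to the space of $H$-structures. Finally, $d$ maps the Fr\'echet space of potentials onto the Fr\'echet space of exact pairs. It has a continuous section by Michael's selection theorem, and its fibres are affine. Hence $\Phi(M)$ is homotopy equivalent to the space of regular half-flat structures in the class $(a,b)$.
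\end{proof}

\begin{theorem}\label{main}
Let $M$ be a connected six-manifold, let $H$ be a real form of $\SL(3,\C)$, and let $a\in H^3(M,\R)$ and $b\in H^4(M,\R)$. Every $H$-structure on $M$ is homotopic to a real analytic half-flat $H$-structure $(\w,\rho)$ with the following properties.
\begin{enumerate}[(i)]
\item $[\rho]=a$ and $[\frac12\w^2]=b$.
\item The solution of \eqref{flow} with this initial value defines a parallel $G$-structure on a neighbourhood of $M\times\{0\}$ diffeomorphic to $M\times\R$. The holonomy group of the Ricci-flat metric $g_t-\ve\,dt^2$ equals $\G_2$ if $H=\SU(3)$, and equals $\G_2^*$ otherwise.
\end{enumerate}
\end{theorem}
\begin{proof}
Orient $M$ by the given structure and choose an analytic representative $\bar u$ of $(a,b)$. Theorem \ref{hprinciple} gives a regular solution in the given homotopy class. Fix $p\in M$. The stalk of $\Phi$ at $p$ is weakly equivalent to $\cO$, hence path connected. So the germ of the solution at $p$ can be deformed to the germ of Lemma \ref{germ}, and this deformation extends to $M$ by Proposition \ref{flexible}. By Proposition \ref{analytic}(ii) we can then make the solution analytic, keeping its homotopy class and full holonomy at $p$.

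By \cite[Corollary 2.6]{CLSS}, it evolves to a parallel $G$-structure on a set $\{|t|<r\}\subset M\times\R$, where $r$ is a positive smooth function on $M$. The holonomy group is contained in the connected group $G$. Its Lie algebra contains the values of all $\nabla^jR$ at $(p,0)$, which span a space of dimension $14$. Hence it equals $G$.
\end{proof}

\begin{Cor}\label{iff}
For a connected orientable six-manifold $M$ the following are equivalent.
\begin{enumerate}[(a)]
\item $M$ admits an $H$-structure.
\item $M$ admits a real analytic half-flat $H$-structure.
\item $M\times\R$ has a metric with holonomy equal to $G$ for which $M\times\{0\}$ has a unit normal of square $-\ve$.
\end{enumerate}
For $H=\SU(3)$ these conditions hold if and only if $M$ is spin.
\end{Cor}
\begin{proof}
Theorem \ref{main} shows that (a) implies (b) and (c). Clearly (b) implies (a), and (c) implies (a) by restricting $(\vf,\psi)$. A manifold with an $\SU(3)$-structure is spin, because $\SU(3)$ is simply connected. Conversely, the real spinor bundle of a spin six-manifold has rank eight. It therefore has a unit section, whose stabiliser is $\SU(3)$.
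\end{proof}

\subsection{Nearly half-flat structures and nearly parallel $G$-structures}
An $H$-structure is \emph{nearly half-flat} for the constant $\lambda\ne0$ if $d\rho=\lambda\sigma$.

\begin{theorem}
Let $M$ be a compact six-manifold and let $\lambda\ne0$. Every $H$-structure on $M$ is homotopic to an analytic nearly half-flat structure for the constant $\lambda$. In particular, if $M$ admits an $H$-structure, then $M\times\R$ admits a $G$-structure with $d\vf=-\ve\lambda*\vf$.
\end{theorem}
\begin{proof}
Take $\bar u=0$. Theorem \ref{hprinciple} and Proposition \ref{analytic} give a regular analytic solution $y$ in the given homotopy class. Choose $P$ as in \eqref{coercive}, write $y+PZ=(\beta,\gamma)$, and consider the equation
\[ C(d\beta+\mu\gamma,\,d\gamma)=0 \]
for $Z$. At $\mu=0$ it has the solution $Z=0$, with invertible linearisation $L_yP$. So it has a small solution for every small $\mu$, and this solution is analytic by ellipticity. The forms $\rho=d\beta+\mu\gamma$ and $\sigma=d\gamma$ satisfy $d\rho=\mu\sigma$. Choose $\mu$ with the sign of $\lambda$ and pass to $(c^3\rho,c^4\sigma)$ with $c=\mu/\lambda$. The last assertion follows from the evolution of analytic nearly half-flat structures in \cite[Section 2.3]{CLSS}.
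\end{proof}

\subsection{Remark on seven-manifolds which are not products}
In the Riemannian case, the bare existence of a metric has a second, topological proof, which is not limited to $M\times\R$. It does not allow us to prescribe cohomology classes.

\begin{Prop}
A connected noncompact seven-manifold $N$ admits a metric with holonomy equal to $\G_2$ if and only if it is spin.
\end{Prop}
\begin{proof}
The condition is necessary because $\G_2$ is simply connected. Let $N$ be spin. It has the homotopy type of a complex of dimension at most six. Since $\pi_i\mathrm{Spin}(7)=0$ for $i\le6$, $i\ne3$, spin bundles of rank seven over $N$ are classified by the class $\frac{p_1}2\in H^4(N,\Z)$, whose reduction modulo two is $w_4$.

We use Poincar\'e duality with compact supports and coefficients in $\Z_2$. The Wu classes $v_1,v_2,v_3$ vanish because $N$ is spin, and $v_4$ vanishes for dimensional reasons. So $w_4=0$, and $\frac{p_1}2(N)=2x$ for an integral class $x$. For all $c\in H^1_c(N,\Z_2)$ we have
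\[ (\mathrm{Sq}^2x)\,c=\mathrm{Sq}^2(xc)=v_2\,xc=0, \]
and hence $\mathrm{Sq}^2x=0$. On a six-complex this is the only obstruction to writing $x$ as the pullback of a generator under a map to $S^4$ \cite{St}.

The total space $Y=\Lambda^2_-S^4$ is homotopy equivalent to $S^4$, and $\frac{p_1}2(Y)$ is twice a generator. Thus $TN$ is a pullback of $TY$. By the submersion theorem for open manifolds \cite{Ph}, there is a local diffeomorphism $N\to Y$. Pull back the analytic metric with holonomy $\G_2$ which Bryant and Salamon \cite{BS} constructed on $Y$. The result has a parallel $\G_2$-structure and infinitesimal holonomy algebra $\mathfrak g_2$, so its holonomy group is $\G_2$.
\end{proof}

\end{document}
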